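\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\E{\mathbb E}\def\T{\mathbb T}\def\dif{\mathrm d}
\def\s{\mathrm s}\def\f{\mathrm f}\def\la{\langle}\def\ra{\rangle}
\def\lap{\lessapprox}\def\Id{\mathrm{Id}}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title[Non-equilibrium fluctuations for the 3D Landau--Lifshitz system]{Non-equilibrium fluctuations for the 3D Landau--Lifshitz--Navier--Stokes equations at fixed coupling}
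\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the linear theory of thermal fluctuations around a moving fluid from the nonlinear, supercritical Landau--Lifshitz--Navier--Stokes system in three dimensions. The viscosity $\nu$, the temperature and the ultraviolet cut-off are fixed at arbitrary values, the size of the domain tends to infinity, and the fluid starts in local equilibrium. As long as the Navier--Stokes equations with the Green--Kubo viscosity $\nu_*>\nu$ have a smooth solution $U$, the mean velocity converges to $U$. The fluctuations converge to the Landau--Lifshitz system linearized at $U$, with $\nu_*$ in both the dissipation and the noise. At each time the convergence holds in total variation, jointly for all Fourier modes. At fixed coupling such a limit was known only for a fluid at rest. The proof is an iterative construction of approximate solutions to the Fokker--Planck equation.
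\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The velocity of a fluid at positive temperature is a random field. Landau and Lifshitz \cite{LL87} modelled it by adding a random stress to the Navier--Stokes equations,
\begin{equation}\label{LL}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=\nu\Delta u+\sqrt{2\nu\theta}\,\operatorname{div}\zeta,\qquad \operatorname{div}u=0 .
\end{equation}
Here $\nu$ is the viscosity, $\theta$ the temperature and $\zeta$ a matrix-valued space-time white noise. In applications one linearizes \eqref{LL} at a deterministic flow, inserts the measured viscosity, and computes correlations from the resulting Gaussian field (see \cite{OS06}).

It is not obvious that this is legitimate. In three dimensions \eqref{LL} is supercritical. For this reason Hofmanov\'a, Zhu and Zhu \cite{HZZ23}, who took \eqref{LL} as their motivation, worked with a noise that is smoother by one derivative. In physics \eqref{LL} comes with a cut-off at a molecular scale \cite{BGME22}, and near the cut-off the nonlinearity cannot be neglected. The renormalization group analysis of Forster, Nelson and Stephen \cite{FNS77} predicts that its only trace on large scales is a finite change of the viscosity. We prove this prediction for the fluctuations around an arbitrary smooth flow.

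Let $\T^3=(\mathbb R/2\pi\mathbb Z)^3$. We pose \eqref{LL} on $N\T^3$, keep the wave numbers of length at most one, and set $u^N(t,x)=Nu(N^2t,Nx)$. Allowing also for a macroscopic force $g$, we obtain on $\T^3$
\begin{equation}\label{main}
\begin{aligned}
\dif u^N+P_N(u^N\cdot\nabla u^N)\,\dif t&=(\nu\Delta u^N+P_Ng)\,\dif t+\lambda\sqrt{2\nu}\,(-\Delta)^{1/2}P_N\dif W,\\
u^N(0)&=P_N(u_0+\lambda\eta),\qquad\qquad \lambda=\sqrt{\theta/N}.
\end{aligned}
\end{equation}
Here $P_N$ projects onto divergence free fields with wave numbers $0<|k|\le N$, $W$ is a cylindrical Wiener process, and $\eta$ is an independent spatial white noise. All fields and noises are divergence free and have spatial mean zero. The limiting equations are
\begin{gather}
\partial_tU+\mathbb P(U\cdot\nabla U)=\nu_*\Delta U+g,\qquad U(0)=u_0,\label{NS}\\
\dif\xi+\mathbb P(U\cdot\nabla\xi+\xi\cdot\nabla U)\,\dif t=\nu_*\Delta\xi\,\dif t+\sqrt{2\nu_*}\,(-\Delta)^{1/2}\dif W,\qquad \xi(0)=\eta,\label{lin}
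\end{gather}
where $\mathbb P$ is the Leray projection. Our results concern the fluctuation field
\[
\xi^N(t)=\lambda^{-1}\big(u^N(t)-\mathbf Eu^N(t)\big).
\]

\begin{theorem}\label{thm:main}
For all $\nu,\theta>0$ there is a constant $\nu_*\in\big(\nu,\nu+\frac{7\theta}{60\pi^2\nu}\big]$ with the following property. Let $u_0$ and $g$ be smooth, and suppose that \eqref{NS} has a smooth solution $U$ on $[0,T]$. Then, as $N\to\infty$,
\[
\sup_{t\le T}\|\mathbf Eu^N(t)-U(t)\|_{L^2}\to0,\qquad
\sup_{t\le T}d_{\rm TV}\big(\operatorname{Law}\xi^N(t),\operatorname{Law}P_N\xi(t)\big)\to0 .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For all $t_1,\dots,t_n\in[0,T]$ and smooth $\phi_1,\dots,\phi_n$, the vector $\big(\int\xi^N(t_i)\cdot\phi_i\big)_{i\le n}$ converges in law to $\big(\int\xi(t_i)\cdot\phi_i\big)_{i\le n}$.
\end{corollary}

No smallness is imposed on $U$, on $T$, or on the coupling $\sqrt\theta/\nu$, which is the Reynolds number at the cut-off.

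\subsection{Singular SPDEs}

Regularity structures \cite{Hai14} and paracontrolled calculus \cite{GIP15} apply to subcritical equations. For the 3D Navier--Stokes equations forced by space-time white noise they give local solutions \cite{ZZ15}, and global non-unique solutions were constructed in \cite{HZZ23}. At and above criticality the results closest to ours are the following.

\begin{itemize}
\item Kotitsas, Romito, Yang and Zhu \cite{KRYZ25} proved that the stationary solution of the truncated system \eqref{LL} has Gaussian large scale fluctuations with an enhanced viscosity. Up to the shape of the cut-off, this is the case $u_0=g=0$ of Corollary~\ref{cor:main}. Their proof follows the work of Cannizzaro, Gubinelli and Toninelli \cite{CGT24} on the Burgers equation. Earlier results on \eqref{LL} are in \cite{CK24,JP24}.
\item Superdiffusive central limit theorems for critical equations of Burgers type were obtained in \cite{CMT25,CKM26}. These also describe fluctuations around equilibrium.
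\item Gess, Heydecker and Wu \cite{GHW23} proved large deviation estimates for \eqref{LL} away from equilibrium. For the Galerkin system \eqref{main} their hypothesis reads $\lambda^2N^5\to0$, and the viscosity is not renormalized. At fixed coupling one has $\lambda^2N=\theta$.
\item Debussche and Hofmanov\'a \cite{DH26} studied fluctuations around two dimensional flows that are advected by a prescribed random field.
\end{itemize}

The equilibrium results cannot be transferred to \eqref{main} by a change of measure. If $u_0\ne0$, the initial law has relative entropy of order $N$ with respect to equilibrium. A pathwise perturbation argument is not available either, since the thermal velocity is of size $N$ while $U$ is of size one.

\subsection{Fluctuations away from equilibrium}

The scaling in \eqref{main} is the incompressible limit in which Esposito, Marra and Yau \cite{EMY96} and Quastel and Yau \cite{QY98} derived the Navier--Stokes equations from lattice gases. Those results are laws of large numbers and large deviation estimates. Equilibrium fluctuations of these models were treated in \cite{BEM03}. Non-equilibrium central limit theorems are known, for instance, for one dimensional Ginzburg--Landau models \cite{CY92}, for weakly asymmetric exclusion processes \cite{JM18}, and for dilute hard spheres on short time intervals \cite{BGSS23}. We are not aware of such a theorem in the Navier--Stokes limit of a model whose viscosity is renormalized by the interaction.

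The difficulty is one of precision. The standard tool is the fluctuation-dissipation equation \cite{LY97}. It replaces the momentum flux by a viscous stress with a relative error $o(1)$. Around a moving fluid the stress is $\sqrt N$ times larger than the fluctuations, so this leaves an error $o(\sqrt N)$ in the equation for $\xi^N$.

\subsection{Decomposition}

We work with the density $f$ of $u^N/\lambda$ with respect to white noise. It solves a Fokker--Planck equation, whose evolution is a contraction in $L^1$. It is therefore enough to construct an approximate solution. Writing $f$ as a Wick exponential $e^{\diamond\Phi/\lambda}$ amounts to passing to cumulants in Hopf's equation \cite{Hop52}. The equation for $\Phi$ has the form of a Navier--Stokes equation with values in Fock space. The first chaos of $\Phi$ is the mean velocity, and the second gives the covariance. Four further ideas are needed.

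\begin{itemize}
\item The correlations near the cut-off involve chaoses of unbounded order, and our bounds do not control their Wick powers. So we exponentiate only the part $\Phi^\s$ of $\Phi$ that depends on wave numbers below $N^{2/3}$. The remainder $\Phi^\f$ is kept linear:
\[
f\approx e^{\diamond\Phi^\s/\lambda}\diamond(1+\Phi^\f/\lambda).
\]
The additional nonlinear term is small because $\lambda^{-1}\ll N^{2/3}$.
\item The energy norm of $\Phi$ does not resolve fluctuations. We weight each Hermite polynomial by a negative power of its \emph{lowest} wave number. A relative error $N^{-c}$ in the weighted norm, with $c$ small, is then negligible for the cumulants of order two and higher. The weight is compatible with the dynamics by the estimate \eqref{off}, which is uniform in the order of the chaos.\item The linearized equation is solved approximately in two steps: first with a large mass, and then with the effective viscosity. This adapts the scheme of Armstrong, Hannukainen, Kuusi and Mourrat \cite{AHKM21} from elliptic homogenization.
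\item Each iteration reduces the error by a fixed power of $N$, so finitely many suffice. The resulting mean velocity is a polynomial in the initial perturbation. This yields the response to perturbations of size $\lambda$, and hence the law at several times.
\end{itemize}

\subsection{Final remarks}

If $u_0\neq0$, the law of $\xi(t)$ does not remain white noise. Its covariance differs from the identity by a Hilbert--Schmidt operator, which carries the non-equilibrium correlations discussed in \cite{OS06}. Theorem~\ref{thm:main} says that this is the only deviation from local equilibrium that survives in the limit. The statement resembles the norm approximation of a Bose gas in the Gross--Pitaevskii regime \cite{COS23}, with $\nu_*$ in the role of the scattering length.

We centre at the expectation. We expect that $\mathbf Eu^N-U=o(N^{-1/2})$, but we do not prove this. Nor do we prove tightness in path space, or anything beyond a possible singularity of $U$.

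\subsubsection*{Organization of the paper}
Section~\ref{s:pre} contains the notation and the basic bounds in Fock space. Section~\ref{s:eq} treats the equilibrium problem that defines $\nu_*$. The ansatz and the weighted norms are introduced in Section~\ref{s:dec}. In Section~\ref{s:set} we state the iteration proposition and deduce the main results from it. Section~\ref{s:est} provides the weighted estimates, and Section~\ref{s:it} carries out the iteration. Appendix~\ref{a:visc} proves the convergence of the viscosity, and Appendix~\ref{a:lin} collects estimates for linear equations.

\section{Preliminaries}\label{s:pre}

The parameter $N$ is always large. We write $a\lesssim b$ if $a\le Cb$, and $a\lap b$ if $a\le C(\log N)^Cb$, with $C$ independent of $N$. The constants may depend on $\nu,\theta,T,U,g$ and on the constants in assumptions about degrees of polynomials. A degree is called \emph{bounded} if it is bounded independently of $N$.

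\subsection{Function spaces}

We denote by $(\cdot,\cdot)$ and $|\cdot|$ the scalar product and norm of $L^2(\T^3)$. Let $H_K$ be the range of $P_K$. Let $\{e\}$ be a real orthonormal basis of $H_N$ with $-\Delta e=k_e^2e$. For divergence free $u$, the form $b(u,\phi,\phi')=(u\cdot\nabla\phi,\phi')$ is antisymmetric in $\phi,\phi'$.

Let $\mu$ be the standard Gaussian measure on $H_N$, with variable $v$ and expectation $\E$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, also for Hilbert space valued functions and for tensor products. Set $\ell_\phi(v)=(v,\phi)$ and $DF=\sum_e(\partial_eF)e$. For a set $I$ of frequencies, $v_I$ and $D_I$ are the parts of $v$ and $D$ with $k_e\in I$.

We regard a Hermite polynomial of degree $n_e$ in each coordinate $\ell_e$ as a \emph{configuration} with $n_e$ \emph{particles} of frequency $k_e$. The operators $\cN$ and $\cD$ multiply it by $\sum n_e$ and $\sum n_ek_e^2$, respectively. The projection onto the $n$-th chaos $\{\cN=n\}$ is $J_n$. For $F$ of mean zero let $\|F\|_\kappa=\|\cD^{\kappa/2}F\|$. Then
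\[
\|DF\|=\|\cN^{1/2}F\|,\qquad\|\nabla DF\|=\|F\|_1 .
\]
We let $\Pi_{>K}$ and $\Pi_{\le K}$ be the conditional expectations given $v_{>K}$ and $v_{\le K}$. They keep the configurations in which \emph{all} frequencies are $>K$, respectively $\le K$. They are not complementary. All these projections commute with each other and with $\cD$.

\subsection{Wick products}

The Wick product $\diamond$ is the commutative and associative product determined by $\ell_e\diamond F=\ell_eF-\partial_eF$ (see \cite{Jan97}). The operators $\partial_e$ and $\cD$ are derivations for it. As a map from the tensor product of the $m$-th and $n$-th chaoses it has norm at most $\binom{m+n}{m}^{1/2}$. For an operator $A$ on $H_N$ we set $\dif\Gamma(A)F=\sum_e\ell_{Ae}\diamond\partial_eF$. Then $\la\dif\Gamma(A)F,G\ra=\E(ADF,DG)$.

\begin{lemma}\label{l:wick}
Let $F_a,G_a$ be finitely many polynomials of degree $\lap1$. Suppose that, for some $K\in[0,N]$, the $F_a$ have bounded degree in $v_{\le K}$ and the $G_a$ have bounded degree in $v_{>K}$. Then
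\[
\Big\|\sum_aF_a\diamond G_a\Big\|\lap\Big\|\sum_aF_a\otimes G_a\Big\| .
\]
If the $F_a$ have mean zero, the same holds with $\|\cdot\|_{-1}$ on the left and $\cD^{-1/2}F_a$ on the right. The same is true for the $G_a$.
\end{lemma}

\begin{proof}
Both $L^2(\mu)$ and $\diamond$ factorize over the two groups of variables. In each group one of the two degrees is bounded, so the binomial coefficients are $\lap1$. For the second claim, note that the product intertwines $\cD\otimes1+1\otimes\cD$ with $\cD$.
\end{proof}

\subsection{The Fokker--Planck operator}

The density $f$ of $u^N/\lambda$ with respect to $\mu$ solves
\begin{equation}\label{FP}
\partial_tf=\cL f+\lambda^{-1}\ell_g\diamond f,\qquad \cL=-\nu\cD+\cA,\qquad \cA F=\lambda b(v,v,DF).
\end{equation}
The matrix $\sum_ee\otimes e$ does not depend on $x$, so $\sum_eb(e,e,\cdot)=0$. Using this and the antisymmetry of $b$, we find $\cA=\cA_++\cA_-$, where
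\begin{equation}\label{Apm}
\cA_+F=\sum_ew(e)\diamond\partial_eF,\qquad
\cA_-F=-\lambda\sum_{e,e',e''}b(e,e',e'')\,\ell_{e''}\diamond\partial_e\partial_{e'}F,
\end{equation}
and $w(\phi)=\cA\ell_\phi=\lambda b(v,v,\phi)$ lies in the second chaos. The same two facts and a Gaussian integration by parts in the second argument of $b$ give
\begin{equation}\label{weak}
\la\cA F,G\ra=-\lambda\E\,b(v,DF,DG).
\end{equation}
In particular $\cA$ is skew-symmetric. From \eqref{Apm} we obtain the Leibniz rule
\begin{gather}
\cL(F\diamond G)=\cL F\diamond G+F\diamond\cL G+2\lambda\cB(F,G),\label{leib}\\
\cB(F,G)=-\frac12\sum_{e,e',e''}\big(b(e,e',e'')+b(e',e,e'')\big)\,\ell_{e''}\diamond\partial_eF\diamond\partial_{e'}G .\label{defB}
\end{gather}
Thus $\cB$ deletes one particle from each factor and creates a new one.

\begin{lemma}\label{l:A}
Let $K\le L\le N$.
\begin{enumerate}
\item For $I\subset(0,K]$ and $H_N$-valued polynomials $X,Y$,
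\begin{equation}\label{sector}
\lambda|\E\,b(v_I,X,Y)|\lesssim(K/N)^{1/2}\|\nabla X\|\,\|(\cN+1)^{1/2}\nabla Y\| .
\end{equation}
In particular, $\|\cA F\|_{-1}\lesssim\|\cN^{1/2}F\|_1$.
\item For $\phi\in H_N$,
\begin{equation}\label{wbd}
\begin{aligned}
\|(1-\Pi_{>K})w(\phi)\|_{-1}&\lesssim\lambda K^{1/2}|\nabla\phi|,\\
\|(1-\Pi_{>K})(1-\Pi_{\le L})w(\phi)\|_{-1}&\lesssim\lambda K^{3/2}L^{-1}|\nabla\phi| .
\end{aligned}
\end{equation}
\item Let $F,G$ be polynomials of any degree in the range of $J_{\ge2}$, with $F=\Pi_{>L}F$ and $\Pi_{>K}G=0$. Then
\begin{equation}\label{off}
|\la\cA F,G\ra|\lesssim(K/L)\|F\|_1\|G\|_1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Theta_{ij}=\Delta^{-1}(\partial_iv_I^j-\partial_jv_I^i)$. This matrix is antisymmetric and has divergence $v_I$. Hence $b(v_I,X,Y)=-\sum_{i,j}\int\Theta_{ij}\,\partial_jX\cdot\partial_iY$. For each $x$, $\Theta(x)$ lies in the first chaos and has variance $\lesssim\sum_{0<|k|\le K}|k|^{-2}\lesssim K$. Now use $\|\ell_\phi F\|\le2|\phi|\,\|(\cN+1)^{1/2}F\|$.

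(2) We have $w(\phi)=-\lambda b(v,\phi,v)$. So its kernel at the wave vectors $(l,l')$ is bounded by $C\lambda|l+l'||\hat\phi(l+l')|$. Square, divide by $|l|^2+|l'|^2$, and sum over $|l|\le K$ with $l+l'$ fixed. In the second bound we have in addition $|l'|>L$.

(3) Let $v_1,v_2,v_3$ be the parts of $v$ with frequencies in $(0,K]$, $(K,L]$ and $(L,N]$. We use \eqref{weak}. Since $DF$ is independent of $v_1$ and $\|DF\|\le L^{-1}\|F\|_1$,
\[
\lambda|\E\,b(v_1,DF,DG)|=\lambda|\E\,b(v_1,DG,DF)|\lesssim\lambda K^{3/2}L^{-1}\|F\|_1\|G\|_1 .
\]
Next, $\E\,b(v_2+v_3,DF,D_{>K}G)=0$ because $\Pi_{>K}G=0$.

It remains to bound $\lambda\E\,b(v_2+v_3,DF,D_{\le K}G)$. Only the configurations of $G$ with exactly one particle in $v_1$ and at most one in $v_2$ contribute. Those without a particle in $v_3$ have exactly one in $v_2$, as $J_1G=0$. They contribute zero: the term with $v_3$ is odd in $v_2$, and the term with $v_2$ contains the factor $\E\,DF=0$. On the remaining part $G'$ of $G$ we have $\cN\le3L^{-2}\cD$. Hence
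\[
\|(\cN+1)^{1/2}\nabla D_{\le K}G'\|\le K\|\cN^{1/2}G'\|\lesssim(K/L)\|G\|_1,
\]
and \eqref{sector} concludes the proof.
\end{proof}

\begin{lemma}\label{l:B}
Let $F_a,G_a$ be as in Lemma~\ref{l:wick}. Let $\cB'$ be the part of the sum \eqref{defB} with $k_e\in I$, $k_{e'}\in I'$, $k_{e''}\in I''$. Then
\[
\Big\|\sum_a\cB'(F_a,G_a)\Big\|_{-1}\lap L^{3/2}\Big\|\sum_aD_IF_a\otimes D_{I'}G_a\Big\|
\]
if $I$ or $I'$ is contained in $(0,L]$. If there is only one index $a$, this also holds when $I''\subset(0,L]$.
\end{lemma}

\begin{proof}
Test with $F'$ and move the derivative in $b$ onto $DF'$. By Plancherel's theorem and Lemma~\ref{l:wick}, the square of the left hand side is
\[
\lap\sum_{|k''|\in I''}\Big\|\sum_{k+k'=k''}\sum_a\widehat{D_IF_a}(k)\otimes\widehat{D_{I'}G_a}(k')\Big\|^2 .
\]
In the first case the sum over $k+k'=k''$ has $\lesssim L^3$ terms. In the second case the outer sum has $\lesssim L^3$ terms. In both cases we conclude by the Cauchy--Schwarz inequality.
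\end{proof}

\section{The equilibrium problem}\label{s:eq}

\subsection{The effective viscosity}

We start from a truncated fluctuation-dissipation equation, as in \cite{LY97,CGT24,KRYZ25}. What we need in addition is the algebraic bound \eqref{rate}.

Let $n_*=\lceil\log^3N\rceil$. For $\phi\in H_N$ let $\Psi(\phi)$ be the polynomial in the chaoses $2,\dots,n_*$ such that
\begin{equation}\label{corr}
J_n\big(\cL\Psi(\phi)+w(\phi)\big)=0,\qquad 2\le n\le n_* .
\end{equation}
It exists and is unique because $\la\cL F,F\ra=-\nu\|F\|_1^2$. Define an operator $A_N$ on $H_N$ by
\[
(A_N\phi,\phi')=\nu(\nabla\phi,\nabla\phi')+\la\Psi(\phi),w(\phi')\ra .
\]
This is the Green--Kubo formula in finite volume. By the skew-symmetry of $\cA$,
\begin{equation}\label{FD}
\cL\big(\ell_\phi+\Psi(\phi)\big)=-\ell_{A_N\phi}+J_{n_*+1}\cA\Psi(\phi).
\end{equation}

\begin{proposition}\label{p:corr}
The operator $A_N$ is symmetric, commutes with translations, and satisfies $\nu(-\Delta)\le A_N\lesssim-\Delta$. There are $\alpha\in(0,1/4]$ and $c>0$, depending only on $\nu,\theta$, such that for all $K\le N$ and $n\ge2$
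\begin{equation}\label{rate}
\|(1-\Pi_{>K})\Psi(\phi)\|_1\lesssim(K/N)^\alpha|\nabla\phi|,\qquad\|J_{\ge n}\Psi(\phi)\|_1\lesssim e^{-c\sqrt n}|\nabla\phi| .
\end{equation}
Moreover, there is $\nu_*$ in the interval given in Theorem~\ref{thm:main} such that $A_N\phi\to-\nu_*\Delta\phi$ for every trigonometric polynomial $\phi$.
\end{proposition}

\begin{proof}
Testing \eqref{corr} with $\Psi(\phi)$ gives $\la\Psi(\phi),w(\phi)\ra=\nu\|\Psi(\phi)\|_1^2$. Together with \eqref{wbd} for $K=N$, this proves the bounds on $A_N$. The construction is translation invariant. The substitution $v\mapsto-v$ fixes $w(\phi)$ and turns $\cL$ into its adjoint, so $A_N$ is symmetric.

For \eqref{rate} we apply Lemma~\ref{l:CT} twice. For the first bound take the blocks $E_i=\Pi_{>2^{-i-1}N}-\Pi_{>2^{-i}N}$. By \eqref{off} the hypothesis holds with $\Lambda\lesssim1$, and by \eqref{wbd} we have $\|E_iw(\phi)\|_{-1}\lesssim2^{-i/2}|\nabla\phi|$. For the second bound take the blocks $J_2,\dots,J_{n-1},J_{\ge n}$, for which $\Lambda\lesssim\sqrt n$ by \eqref{sector}. The last claim is proved in Appendix~\ref{a:visc}.
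\end{proof}

\subsection{Two-scale expansion}

For the rest of the paper we fix
\begin{equation}\label{par}
K_1=N^{8/12},\quad K_2=N^{9/12},\quad K_3=N^{10/12},\quad K_4=N^{11/12},\quad\sigma=\alpha/96,\quad\rho=N^{-\sigma}.
\end{equation}
Thus $N^{-1/12}\le(K_4/N)^\alpha=\rho^8$. Let $\psi=\Pi_{>K_4}\Psi$ and $\cG=\dif\Gamma(A_N)$. For a polynomial $F$ in $v_{\le K_3}$ define
\[
\cT F=F+\psi(DF),\qquad\psi(DF)=\sum_e\psi(e)\diamond\partial_eF .
\]
The two factors in this sum depend on disjoint sets of variables.

\begin{lemma}\label{l:two}
Let $F=\Pi_{\le K_3}F$ have mean zero and degree $\lap1$. Then
\[
\|\psi(DF)\|_1\lap\|F\|_1,\qquad\|\psi(DF)\|_{-1}\lap\rho^8\|F\|_{-1},\qquad\|(\cL\cT+\cG)F\|_{-1}\lap\rho^8\|F\|_1 .
\]
\end{lemma}

\begin{proof}
We have $\|\psi(\phi)\|_\kappa\lesssim K_4^{\kappa-1}|\nabla\phi|$ for $\kappa\le1$. Bounds on linear maps persist after tensoring with the identity. Since $\cD\lap K_3^2$ on $F$, the first two claims follow.

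Let $r(\phi)=\cL(\ell_\phi+\psi(\phi))+\ell_{A_N\phi}$. By \eqref{FD}, \eqref{rate} and \eqref{sector} we have $\|r(\phi)\|_{-1}\lap\rho^8|\nabla\phi|$. From \eqref{Apm} and \eqref{leib},
\[
(\cL\cT+\cG)F=\sum_er(e)\diamond\partial_eF+\sum_e\psi(e)\diamond\cL\partial_eF+2\lambda\sum_e\cB(\psi(e),\partial_eF)+\cA_-F .
\]
Here $r(e)$ has degree at most two in $v_{\le K_3}$, and $\cL\partial_eF$ has degree at most two in $v_{>K_3}$. By Lemma~\ref{l:wick}, the first sum has norm $\lap\rho^8\|F\|_1$, and the second has norm
\[
\lap K_4^{-1}\Big(\sum_ek_e^2\|\cL\partial_eF\|_{-1}^2\Big)^{1/2}\lap K_3K_4^{-1}\|F\|_1 .
\]
By Lemma~\ref{l:B}, the third has norm $\lap\lambda K_3^{3/2}K_4^{-1}\|F\|_1$. Finally, $\cA_-F$ depends only on $v_{\le2K_3}$, so \eqref{weak} and \eqref{sector} give $\|\cA_-F\|_{-1}\lap(K_3/N)^{1/2}\|F\|_1$.
\end{proof}

\section{Approximate solutions}\label{s:dec}

\subsection{Formal decomposition}

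Frequencies $\le K_1$ are called \emph{slow} and the others \emph{fast}. We write $F^\s=\Pi_{\le K_1}F$ and $F^\f=F-F^\s$. Every configuration in $F^\f$ contains a fast particle. A polynomial is \emph{admissible} if it has mean zero, degree $\lesssim\log^3N$, and bounded degree in the slow variables.

Let $\Phi$ be admissible and time dependent. Formally, \eqref{leib} gives
\begin{equation}\label{formal}
(\cL+\lambda^{-1}\ell_g\diamond{}-\partial_t)\Big(e^{\diamond\Phi^\s/\lambda}\diamond(1+\Phi^\f/\lambda)\Big)=\lambda^{-1}e^{\diamond\Phi^\s/\lambda}\diamond\cR(\Phi),
\end{equation}
where
\begin{equation}\label{defR}
\begin{aligned}
\cR(\Phi)&=(\cL-\partial_t)\Phi+\ell_g+\cB(\Phi^\s,\Phi^\s+2\Phi^\f)+\lambda^{-1}\cH(\Phi)\diamond\Phi^\f,\\
\cH(\Phi)&=(\cL-\partial_t)\Phi^\s+\ell_g+\cB(\Phi^\s,\Phi^\s).
\end{aligned}
\end{equation}
We take \eqref{defR} as the definition of the error $\cR(\Phi)$. It is again admissible, and $\cH(\Phi)$ has bounded degree. The exponential series will be truncated in the proof of Theorem~\ref{thm:quant}.

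\subsection{Weighted norms}

We sort the configurations with at least two particles by their lowest frequency:
\[
Q_0=J_1+\Pi_{>K_1}J_{\ge2},\qquad Q_i=\big(\Pi_{>2^{-i}K_1}-\Pi_{>2^{1-i}K_1}\big)J_{\ge2},\quad i\ge1 .
\]
These projections sum to the identity on polynomials of mean zero, and $Q_i=0$ unless $2^i\le2K_1$. Let $\gamma=\frac34-\frac32\sigma$, so that $K_1^\gamma=\rho\sqrt N$. Define
\[
\|F\|_{\kappa,\gamma}^2=\sum_i2^{2\gamma i}\|Q_iF\|_\kappa^2,\qquad[F]_\kappa=\sup_{t\le T}\|F(t)\|_{\kappa,\gamma},\qquad\nn F=[F]_1+[\partial_tF]_{-1}.
\]
On the range of $Q_iJ_{\ge2}$ we have $\cD^{1/2}\gtrsim(2^{-i}K_1)^\gamma$. Therefore
\begin{equation}\label{gain}
\|J_{\ge2}F\|\lesssim\lambda\rho^{-1}\|F\|_{1,\gamma},\qquad\|F^\f\|_{\kappa,\gamma}\le K_1^{\kappa-1}\|F\|_{1,\gamma}\quad(\kappa\le1).
\end{equation}
The first inequality is the reason for the weight.

\section{Iteration set-up and results}\label{s:set}

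The iteration starts from a slow deterministic flow $V$, defined in $H_{K_1}$ by
\[
\partial_tV+A_NV+P_{K_1}(V\cdot\nabla V)=P_{K_1}g,\qquad V(0)=P_{K_1}u_0 .
\]
Let $M\phi=P_N(V\cdot\nabla\phi+\phi\cdot\nabla V)$ and $M_\s=P_{K_1}MP_{K_1}$. Set $\cM=\dif\Gamma(M)$ and $\cM_\s=\dif\Gamma(M_\s)$. Note that
\begin{equation}\label{BV}
\cB(\ell_V,\ell_V)=-\ell_{V\cdot\nabla V},\qquad2\cB(\ell_V,F)=-\cM F .
\end{equation}
Let $S_N(t,s)$ be the propagator of $\partial_t+A_N+M_\s$ on $H_{K_1}$, and let
\begin{equation}\label{cov}
\mathsf C_N(t,s)=-\int_s^tS_N(t,\tau)(M_\s+M_\s^*)(\tau)S_N(t,\tau)^*\,\dif\tau .
\end{equation}
Both operators are extended by zero to the other modes. We write $S(t,s)$ for the propagator of the deterministic part of \eqref{lin}. We write $\Id+\mathsf C(t,s)$ for the covariance at time $t$ of the solution to \eqref{lin} started from white noise at time $s$. The following deterministic lemma is proved in Appendix~\ref{a:lin}.

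\begin{lemma}\label{l:det}
We have $V\to U$ in $C([0,T];H^k)$ for every $k$. Uniformly in $0\le s\le t\le T$:
\begin{enumerate}
\item $S_N(t,s)$ is bounded on $H^1$, and $S_N(t,s)\phi\to S(t,s)\phi$ in $L^2$ for trigonometric polynomials $\phi$;
\item $\Id\lesssim\Id+\mathsf C_N(t,s)\lesssim\Id$, and $\mathsf C_N(t,s)\to\mathsf C(t,s)$ in Hilbert--Schmidt norm.
\end{enumerate}
\end{lemma}

To treat several times, we allow a perturbation $h\in H_{K_1}$ of the initial profile. Define
\begin{equation}\label{Phi0}
\mathsf c(t)=\frac12\sum_e\ell_{\mathsf C_N(t,0)e}\diamond\ell_e,\qquad Z(t)=\ell_{S_N(t,0)h}+\lambda\mathsf c(t),\qquad\Phi_0=\cT(\ell_V+Z).
\end{equation}
The core of the paper is the next proposition, which is proved in Section~\ref{s:it}. Its constants, including the degree bounds, depend on $q$.

\begin{proposition}\label{p:it}
Let $h\in H_{K_1}$ with $|\nabla h|\le\rho$. For every $q\ge0$ there is an admissible $\Phi_q$, of class $C^1$ in time, such that $\Phi_q(0)=\Phi_0(0)$ and
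\begin{equation}\label{ind}
\nn{\Phi_q}\lap1,\qquad\nn{\Phi_q-\Phi_0}\lap\rho^2,\qquad[\cR(\Phi_q)]_{-1}\lap\rho^{q+2}.
\end{equation}
Moreover, $\Phi_q$ is a polynomial in $h$ of degree at most $3^q$.
\end{proposition}

It yields a Gaussian approximation with an algebraic rate. We write $\mathsf N(m,\Sigma)$ for the Gaussian law on $H_N$ with mean $m$ and covariance $\Sigma$.

\begin{theorem}\label{thm:quant}
Let $h\in H_{K_1}$ with $|\nabla h|\le\rho$, and start the equation in \eqref{main} from the law $\mathsf N(V(0)+h,\lambda^2\Id)$. There is $m(t;h)\in H_{K_1}$, polynomial in $h$ of bounded degree, such that uniformly in $t\le T$
\begin{gather}
\big|\nabla\big(m(t;h)-V(t)-S_N(t,0)h\big)\big|\lap\rho^2,\label{mean}\\
d_{\rm TV}\Big(\operatorname{Law}u^N(t),\mathsf N\big(m(t;h),\lambda^2(\Id+\mathsf C_N(t,0))\big)\Big)\lap\rho .\label{TV}
\end{gather}
The same holds with any initial time $s\in[0,T]$ in place of $0$.
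\end{theorem}

\begin{proof}
Fix $q$ with $\sigma(q-1)\ge4$, and let $\Phi=\Phi_q$. Define $m$ by $\ell_m=J_1\Phi^\s$. Since $\Phi_0^\s=\ell_V+Z$, the bound \eqref{mean} follows from \eqref{ind}. Write
\[
\Phi^\s/\lambda=\chi_0+\chi,\qquad\chi_0=\ell_m/\lambda+\mathsf c,\qquad G=1+\Phi^\f/\lambda .
\]
Then $\chi=\lambda^{-1}J_{\ge2}(\Phi-\Phi_0)^\s$ has bounded degree. By \eqref{gain} and \eqref{ind},
\[
\|\chi\|\lap\rho,\qquad\|G-1\|\lap N^{-1/6}.
\]

\emph{Step 1: the Gaussian factor.} Let $\Sigma=\Id+\mathsf C_N(t,0)$, and let $\mathfrak g$ be the density of $\mathsf N(m/\lambda,\Sigma)$ with respect to $\mu$. The transform $f\mapsto\E[fe^{(v,\phi)-|\phi|^2/2}]$ turns $\ell_e\diamond$ into multiplication by $(\phi,e)$, and it commutes with $\partial_e$. It maps $\mathfrak g$ to $\exp\big(\lambda^{-1}(m,\phi)+\frac12(\mathsf C_N\phi,\phi)\big)$. Hence $\mathfrak g$ obeys the rules of calculus for $e^{\diamond\chi_0}$.

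Wick multiplication of a density by $\ell_e$ acts on the corresponding measure as $-\partial_e$. So for a polynomial $F$ we have $\mathfrak g\diamond F=\mathfrak g\,\tilde F(\Sigma^{-1/2}(v-m/\lambda))$, where $\tilde F$ is obtained by applying $\Sigma^{-1/2}$ to each particle of $F$. The operator $\Sigma^{-1/2}$ is bounded, and it is the identity on the fast modes. If $F$ has bounded degree in the slow variables, we conclude that
\begin{equation}\label{L1}
\|\mathfrak g\diamond F\|_{L^1(\mu)}\le\|\mathfrak g^{-1/2}(\mathfrak g\diamond F)\|\lesssim\|F\| .
\end{equation}

\emph{Step 2: the approximate density.} Let $e_n=\sum_{j\le n}\chi^{\diamond j}/j!$ and $\tilde f=\mathfrak g\diamond e_q\diamond G$. By \eqref{L1} and Lemma~\ref{l:wick},
\begin{equation}\label{close}
\|\tilde f-\mathfrak g\|_{L^1(\mu)}\le\|\mathfrak g^{-1/2}(\tilde f-\mathfrak g)\|\lap\rho .
\end{equation}
We repeat the computation \eqref{formal}. The only change is that derivatives of $e_q$ produce $e_{q-1}$ and $e_{q-2}$. This gives the exact identity
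\[
(\cL+\lambda^{-1}\ell_g\diamond{}-\partial_t)\tilde f=\mathfrak g\diamond\big(\lambda^{-1}e_q\diamond\cR(\Phi)-(e_q-e_{q-1})\diamond F_1-(e_q-e_{q-2})\diamond F_2\big),
\]
where
\[
F_1=\big((\cL-\partial_t)\chi+2\lambda\cB(\chi_0,\chi)\big)\diamond G+2\lambda\cB(\chi,G),\qquad F_2=\lambda\cB(\chi,\chi)\diamond G .
\]
Admissible polynomials satisfy $\|F\|\lap N\|F\|_{-1}$. So \eqref{ind} and Lemma~\ref{l:bil} give $\|F_1\|+\|F_2\|\lap N^2$. Since $\|e_q-e_{q-1}\|+\|e_q-e_{q-2}\|\lap\rho^{q-1}$, the right hand side of the identity has $L^1(\mu)$ norm $\lap N^2\rho^{q-1}\le N^{-2}$.

\emph{Step 3: stability.} Let $\cP_t$ be the Markov evolution of densities associated with \eqref{FP}. Then
\begin{equation}\label{stab}
\|\cP_t\tilde f(0)-\tilde f(t)\|_{L^1(\mu)}\lap N^{-2}.
\end{equation}
To see this, apply Kato's inequality to the difference and test with a smooth cut-off $\varphi(|v|^2/R)$. Since $b(v,v,v)=0$, the generator applied to this cut-off is bounded uniformly in $R\ge1$ and tends to zero pointwise. Let $R\to\infty$ and use Step 2.

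At time zero $\chi=\mathsf c=0$, so $\mathfrak g(0)$ is the true initial density. Moreover,
\begin{equation}\label{init}
\tilde f(0)=\mathfrak g(0)(1+p),\qquad p=\lambda^{-1}\psi(V(0)+h),\qquad\E[\mathfrak g(0)p^2]\lesssim\lambda^{-2}K_4^{-2}\lesssim N^{-5/6},
\end{equation}
because $\mathfrak g(0)$ and $p$ depend on disjoint variables. Now \eqref{TV} follows from \eqref{close}--\eqref{init}. The construction uses only bounds on $V$ that are uniform in time, so it applies to any initial time.
\end{proof}

We use the following standard fact, which follows from the formula for the relative entropy of two Gaussian laws. If their covariances are bounded below, their total variation distance is bounded by a constant times the $L^2$ distance of the means plus the Hilbert--Schmidt distance of the covariances.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m(t)=m(t;0)$. Since $u_0$ is smooth, the initial law in \eqref{main} is within $O(N^{-1})$ of $\mathsf N(V(0),\lambda^2\Id)$ in total variation. So Theorem~\ref{thm:quant} and Lemma~\ref{l:det} prove both claims with $m$ in place of $\mathbf Eu^N$. It remains to show that $|\mathbf Eu^N(t)-m(t)|=o(\lambda)$ uniformly in $t$.

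Let $f$ be the density of $u^N(t)/\lambda$. Let $\phi\in H_N$ with $|\phi|=1$, and set $Y=(v-m(t)/\lambda,\phi)$. We bound $\E[fY]$ on three regions.

By Girsanov's theorem, the law of $u^N$ has a density with second moment at most $e^{C/\lambda^2}$ with respect to the stationary process with $u_0=g=0$. Hence $\mathbf P(|(u^N(t),\phi)|>a)\lesssim e^{(C-a^2/4)/\lambda^2}$. For a large constant $A$, the region $|Y|>A/\lambda$ therefore contributes $o(1)$.

Next we use $1\le2(1+p)+p^2$, the positivity of $\cP_t$, and \eqref{stab}, \eqref{init}. They give $f\le2|\tilde f|+f'$ with $\|f'\|_{L^1(\mu)}\lesssim N^{-5/6}$. By \eqref{close} we have $\E[|\tilde f|Y^2]\lesssim1$. So the region $\rho^{-1/2}<|Y|\le A/\lambda$ contributes $O(\rho^{1/2}+N^{-1/3})$.

Finally, $Y$ is symmetric under $\mathfrak g\mu$. By \eqref{TV}, the region $|Y|\le\rho^{-1/2}$ contributes $\lap\rho^{1/2}$. All three bounds are uniform in $t$ and $\phi$.
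\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the previous proof we may centre at $m(t)$. Let $\mu_\infty$ be the law of $\eta$. We identify $L^1(\mu)$ with a subspace of $L^1(\mu_\infty)$.

Fix $s<t$, and let $m_s(t;\cdot)$ be given by Theorem~\ref{thm:quant} with initial time $s$. Set $h=m(s)-V(s)$, so that $|\nabla h|\lap\rho^2$. Let $\phi$ be a trigonometric polynomial. The function
\[
\tau\mapsto m_s(t;h+\tau\phi)-V(t)-S_N(t,s)(h+\tau\phi)
\]
is a polynomial of bounded degree. By \eqref{mean} its norm is $\lap\rho^2$ for $|\tau|\le c_\phi\rho$. By Markov's inequality for polynomials, its derivative is $\lap\rho$ on this interval. Since $\lambda\ll\rho$,
\begin{equation}\label{resp}
m_s(t;h+\lambda\phi)=m_s(t;h)+\lambda S_N(t,s)\phi+o(\lambda)\qquad\text{in }L^2 .
\end{equation}

Let $\cP^N$ map the density of $\lambda^{-1}(u^N(s)-m(s))$ to that of $\lambda^{-1}(u^N(t)-m_s(t;h))$. Composed with the conditional expectation onto $L^1(\mu)$, it is a contraction on $L^1(\mu_\infty)$. Let $\cP^\infty$ be the evolution of densities from time $s$ to time $t$ under \eqref{lin}. By \eqref{TV}, \eqref{resp} and Lemma~\ref{l:det}, we have $\cP^NF\to\cP^\infty F$ in $L^1(\mu_\infty)$ for $F=\exp(\ell_\phi-|\phi|^2/2)$. These functions span a dense subspace, so the convergence holds for all $F\in L^1(\mu_\infty)$.

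Take for $F$ the density of $\xi(s)$. We find that the law of $u^N(t)/\lambda$ is asymptotic to the same Gaussian law, whether it is centred at $m_s(t;h)/\lambda$ or at $m(t)/\lambda$. As the covariance is bounded, $|m_s(t;h)-m(t)|=o(\lambda)$. Hence $\cP^N\to\cP^\infty$ strongly also with the centring $m(t)$.

By the Markov property and induction on $n$, we get $\mathbf E\prod_iF_i(\xi^N(t_i))\to\mathbf E\prod_iF_i(\xi(t_i))$ for bounded continuous functions $F_i$ of finitely many modes. Smooth test functions are approximated by trigonometric polynomials, and Theorem~\ref{thm:main} controls the error.
\end{proof}

\section{Weighted estimates}\label{s:est}

\subsection{Linear estimates}

Bounds pass from unweighted to weighted norms through the following observation.

\begin{lemma}\label{l:int}
Let $\delta\le1$. Let $\cE$ be a linear map between two norms for which all $Q_i$ are contractions. If $\|\cE\|\lap\delta$ and $\|Q_j\cE Q_i\|\lap2^{i-j}$ for $j>i$, then $\cE$ has norm $\lap\delta^{1/4}$ between the corresponding weighted norms.
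\end{lemma}

\begin{proof}
There are $O(\log N)$ blocks, and $2^{\gamma k}\min(\delta,2^{-k})\le\delta^{1-\gamma}\le\delta^{1/4}$ for all $k\in\mathbb Z$.
\end{proof}

One part of $\cA$ fails this hypothesis. It is the production of slow correlations by the mean flow,
\[
\cC F=\Pi_{\le K_1}\cA J_1F .
\]
For the rest, \eqref{off} and the second bound in \eqref{wbd} give
\begin{equation}\label{offA}
\|Q_j(\cA-\cC)Q_iF\|_{-1}\lesssim2^{i-j}\|F\|_1,\qquad j>i .
\end{equation}
The first bound in \eqref{wbd} gives $2^{\gamma j}\|Q_j\cC F\|_{-1}\lesssim\lambda K_1^{1/2}2^{(\gamma-1/2)j}\|F\|_1\lesssim\lambda K_1^\gamma\|F\|_1$. Hence, for admissible $F$,
\begin{equation}\label{wL}
\|\cC F\|_{-1}\lesssim N^{-1/6}\|F\|_1,\qquad\|\cC F\|_{-1,\gamma}\lap\rho\|F\|_1,\qquad\|\cA F\|_{-1,\gamma}\lap\|F\|_{1,\gamma}.
\end{equation}

\begin{lemma}\label{l:wT}
Let $F=\Pi_{\le K_3}F$ be admissible and $C^1$ in time. Then
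\[
\nn{\cT F}\lap\nn F,\qquad\big[(\cL-\partial_t)\cT F-(\cC-\cG-\partial_t)F\big]_{-1}\lap\rho^2\nn F .
\]
\end{lemma}

\begin{proof}
The map $F\mapsto\psi(DF)$ creates no slow particles, so $Q_j\cT Q_i=0$ for $j>i$. By Lemmas~\ref{l:two} and~\ref{l:int},
\[
[\psi(DF)]_1\lap[F]_1,\qquad[\psi(D\partial_tF)]_{-1}\lap\rho^2[\partial_tF]_{-1}.
\]
By Lemma~\ref{l:two} and \eqref{wL}, the operator $\cE=\cL\cT+\cG-\cC$ has norm $\lap\rho^8$ from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. The operators $\cD$ and $\cG$ commute with the $Q_i$, and $\cC\cT=\cC$. So $Q_j\cE Q_i=Q_j(\cA-\cC)\cT Q_i$ for $j>i$. We conclude by \eqref{offA} and Lemma~\ref{l:int}.
\end{proof}

\begin{lemma}\label{l:wM}
For admissible $F$,
\[
\|\cM F\|_{-1,\gamma}\lap\|F\|_{0,\gamma},\quad\|\cM_\s F\|_{-1,\gamma}\lesssim\|F\|_{0,\gamma},\quad\|(\cM-\cM_\s)F\|_{-1,\gamma}\lap\rho^2\|F\|_{1,\gamma}.
\]
\end{lemma}

\begin{proof}
We have $|(M\phi,\phi')|\le2\|V\|_{L^\infty}|\phi||\nabla\phi'|$. Hence $\|\cM F\|_{-1}\lesssim\|DF\|\lap\|F\|$. Likewise $\|\cM_\s F\|_{-1}\lesssim\|D_{\le K_1}F\|\lesssim\|F\|$, without a logarithm.

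Both operators preserve the first chaos. Let $j\ge i+2$ with $Q_j\neq0$, and let $L=2^{-i}K_1$. In $Q_j\cM Q_i$ and $Q_j\cM_\s Q_i$, a particle of frequency $>L$ is replaced by one of frequency $\le L/2$. So $V$ can be replaced by its part with frequencies $>L/2$. By Lemma~\ref{l:det}, this part has $L^\infty$ norm $\lesssim L^{-1}\lesssim2^{i-j}$. Schur's test now gives the first two bounds.

In $M-M_\s$ the incoming or the outgoing frequency is fast. Using also $|(M\phi,\phi')|\lesssim|\nabla\phi||\phi'|$, we get $\|(\cM-\cM_\s)F\|_{-1}\lesssim K_1^{-1}\|F\|_1$. Lemma~\ref{l:int} gives the third bound.
\end{proof}

\begin{lemma}\label{l:eff}
Let $r=\Pi_{\le K_3}r$ be admissible and continuous in time. The solution to
\[
(\partial_t+\cG+\cM_\s)F=r,\qquad F(0)=0,
\]
is admissible, depends only on $v_{\le K_3}$, and satisfies $\nn F\lap[r]_{-1}$.
\end{lemma}

\begin{proof}
The operators $\cG$ and $\cM_\s$ preserve the numbers of slow and fast particles, and the range of $\Pi_{\le K_3}$. Moreover, $\cG$ is symmetric, commutes with $\cD$ and the $Q_i$, and is comparable to $\cD$. Thus
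\[
\|e^{-t\cG}r\|_{0,\gamma}\lesssim t^{-1/2}\|r\|_{-1,\gamma},\qquad\|e^{-t\cG}r\|_{1,\gamma}\lap\min(t^{-1},N^2)\|r\|_{-1,\gamma}.
\]
Duhamel's formula, the first inequality, Lemma~\ref{l:wM} and Gronwall's lemma give $[F]_0\lesssim[r]_{-1}$. Here it matters that the bound on $\cM_\s$ has no logarithm. The second inequality then gives $[F]_1\lap[r]_{-1}$, and the equation bounds $\partial_tF$.
\end{proof}

\subsection{Nonlinear estimates}

\begin{lemma}\label{l:bil}
Let $F,G$ be admissible, and let $F$ have bounded degree. Then
\[
\|\cB(F,G)\|_{-1,\gamma}\lap\|F\|_{1,\gamma}\|G\|_{1/2,\gamma},\qquad\lambda^{-1}\|F\diamond G^\f\|_{-1,\gamma}\lap N^{-1/6}\|F\|_{-1,\gamma}\|G\|_{1,\gamma}.
\]
\end{lemma}

\begin{proof}
We may assume that $F=Q_iF$ and $G=Q_{i'}G$, and that each of them lies in the range of $J_1$ or of $J_{\ge2}$. Let $i_0=\max(i,i')$.

Split $k_e$ and $k_{e'}$ in \eqref{defB} into dyadic ranges, and apply Lemma~\ref{l:B} with the smaller of the two. This gives $\|\cB(F,G)\|_{-1}\lap\|F\|_1\|G\|_{1/2}$, which suffices for the blocks $Q_j$ with $j\le i_0+1$.

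Now let $j\ge i_0+2$ and $L=2^{-i_0}K_1$. If both factors lie in the first chaos, then $Q_j\cB(F,G)=0$. Otherwise all the remaining particles, and at least one of the two deleted particles, have frequency $>L$. So the new particle has frequency $\le2^{1-j}K_1\le L/2$, and both deleted particles have frequency $>L/2$. Lemma~\ref{l:B} gives
\[
\|Q_j\cB(F,G)\|_{-1}\lap(2^{-j}K_1)^{3/2}\|D_{>L/2}F\|\|D_{>L/2}G\|\lap2^{3(i_0-j)/2}\|F\|_1\|G\|_{1/2}.
\]
This proves the first bound.

For the second, by \eqref{gain} it suffices to show that $\|F\diamond G^\f\|_{-1,\gamma}\lap\|F\|_{-1,\gamma}\|G^\f\|_{0,\gamma}$. If $J_1F^\s=0$, the product lies in the range of $Q_{i_0}$, and Lemma~\ref{l:wick} applies. It remains to consider $F=\ell_\phi$, where $\phi$ has frequencies in $(2^{-j}K_1,2^{1-j}K_1]$ for some $j\ge1$. The product then lies in the range of $Q_{\max(j,i')}$. The additional weight is compensated by
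\[
\|\ell_\phi\diamond G^\f\|_{-1}\lap|\phi|\,\|G^\f\|_{-1}\le K_1^{-1}|\phi|\,\|G^\f\|\lesssim2^{-j}\|\ell_\phi\|_{-1}\|G^\f\|.\qedhere
\]
\end{proof}

\section{The main iteration -- proof of Proposition~\ref{p:it}}\label{s:it}

\subsection{Construction of the perturbation}

By \eqref{BV}, the leading part of the linearization of $\cR$ is $\cL-\cM-\partial_t$. We construct an approximate inverse of this operator.

\begin{proposition}\label{p:inv}
For given degree bounds there is a linear map $\cI$ with the following properties. If $r$ is admissible and continuous in time, then $\cI r$ is admissible, is $C^1$ in time, vanishes at $t=0$, and
\[
\nn{\cI r}\lap[r]_{-1},\qquad\big[(\cL-\cM-\partial_t)\cI r+r\big]_{-1}\lap\rho\,[r]_{-1}.
\]
\end{proposition}

\begin{proof}
We normalize $[r]_{-1}=1$.

\emph{Step 1: the fast equation with a mass.} Let $n$, with $\log^3N\le n\lesssim\log^3N$, bound the degree of $r$. Let $\cA_\f$ be the part of $\cA$ in which all three frequencies are fast, that is,
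\[
\la\cA_\f F,G\ra=-\lambda\E\,b(v_{>K_1},D_{>K_1}F,D_{>K_1}G).
\]
It leaves the slow particles unchanged and never removes the last fast particle. Hence it commutes with every $Q_i$. Let $X$ solve
\begin{equation}\label{fast}
(\partial_t+K_2^2+\nu\cD-J_{\le2n}\cA_\f)X=r,\qquad X(0)=0 .
\end{equation}
Then $X$ is admissible. We apply Lemma~\ref{l:MR} in each block $Q_i$, with $\Lambda\lesssim\sqrt n$, and obtain
\begin{equation}\label{Xbd}
\nn X+K_2[X]_0+K_2^2[X]_{-1}\lap1 .
\end{equation}
Lemma~\ref{l:CT} with the blocks $J_{\le n},J_{n+1},\dots,J_{2n}$ gives $\|J_{2n}X\|\lesssim e^{-c\sqrt n}$. This is smaller than any power of $N^{-1}$.

The error after this step is
\[
r'=(\cL-\cM-\partial_t)X+r=K_2^2X+(\cA-\cA_\f)X-\cM X+J_{2n+1}\cA_\f X .
\]
By \eqref{Xbd}, \eqref{wL} and Lemma~\ref{l:wM}, we have $[r']_{-1}\lap1$. We claim that
\begin{equation}\label{claim}
[(1-\Pi_{\le K_3})r']_{-1}\lap\rho^2 .
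\end{equation}
The term $K_2^2X$ contributes $\lap K_2/K_3$, and the last two terms contribute $\lap K_2^{-1}$. For the remaining term, let $G$ have degree $\lap1$ and $\Pi_{\le K_3}G=0$, so that $\|G\|\le K_3^{-1}\|G\|_1$. In $\la(\cA-\cA_\f)X,G\ra$ at least one of the three arguments of $b$ in \eqref{weak} is slow. So \eqref{sector} gives
\begin{align*}
|\la(\cA-\cA_\f)X,G\ra|&\lap(K_1/N)^{1/2}\|X\|_1\|G\|_1+K_1\|X\|\|G\|_1+K_1\|X\|_1\|G\|\\
&\lap N^{-1/12}\big(\|X\|_1+K_2\|X\|\big)\|G\|_1 .
\end{align*}
This holds for every admissible $X$. Since $(1-\Pi_{\le K_3})\cC=0$, the off-diagonal blocks of $(1-\Pi_{\le K_3})(\cA-\cA_\f)$ are bounded by \eqref{offA}. Lemma~\ref{l:int} and \eqref{Xbd} now prove \eqref{claim}.

\emph{Step 2: the effective equation.} Let $F$ be given by Lemma~\ref{l:eff} with the source $\Pi_{\le K_3}r'$. Define $\cI r=X+\cT F$. By \eqref{Xbd} and Lemmas~\ref{l:wT} and~\ref{l:eff}, we have $\nn F+\nn{\cI r}\lap1$. By Lemma~\ref{l:wT}, the total error equals
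\[
(1-\Pi_{\le K_3})r'+\cC F+(\cM_\s-\cM)F-\cM\psi(DF),
\]
up to a term of norm $\lap\rho^2$. The first and third terms have norm $\lap\rho^2$, by \eqref{claim} and Lemma~\ref{l:wM}. The second has norm $\lap\rho$ by \eqref{wL}. The fourth has norm $\lap[\psi(DF)]_0\lap K_4^{-1}$.
\end{proof}

\subsection{The initial step}

By Lemma~\ref{l:det} we have $\nn{\ell_V}\lesssim1$. Since $\cC\ell_V=-\lambda(M_\s v,v)$, the definitions \eqref{cov} and \eqref{Phi0} say that
\begin{equation}\label{eqZ}
(\partial_t+\cG+\cM_\s)Z=\cC\ell_V,\qquad Z(0)=\ell_h .
\end{equation}
Lemma~\ref{l:det} bounds the first chaos of $Z$. Lemma~\ref{l:eff} and \eqref{wL} bound the second. Together with Lemma~\ref{l:wT} this gives
\begin{equation}\label{Zbd}
\nn Z\lap\rho,\qquad\nn{\Phi_0}\lap1 .
\end{equation}

By \eqref{wL} and Lemma~\ref{l:bil}, for admissible $\Phi,X$ with $\nn\Phi+\nn X\lap1$,
\begin{equation}\label{Hbd}
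[\cH(\Phi)]_{-1}\lap1,\qquad[\cH(\Phi+X)-\cH(\Phi)]_{-1}\lap\nn X .
\end{equation}
By Lemma~\ref{l:bil} and \eqref{gain}, the terms $2\cB(\Phi_0^\s,\Phi_0^\f)$ and $\lambda^{-1}\cH(\Phi_0)\diamond\Phi_0^\f$ in $\cR(\Phi_0)$ therefore have norm $\lap N^{-1/6}$. To the other terms we apply Lemma~\ref{l:wT}, \eqref{BV}, \eqref{eqZ} and the equation for $V$. Up to a term of norm $\lap\rho^2$, we find that $\cR(\Phi_0)$ equals
\[
\cC Z+(\cM_\s-\cM)Z+\cB(Z,Z)+\ell_{(P_N-P_{K_1})(g-V\cdot\nabla V)} .
\]
The first three terms have norm $\lap\rho^2$, by \eqref{Zbd}, \eqref{wL} and Lemmas~\ref{l:wM} and~\ref{l:bil}. The last has norm $\lesssim K_1^{-1}$. This proves \eqref{ind} for $q=0$.

\subsection{Verification of the inductive estimates}

Suppose that $\Phi_q$ satisfies \eqref{ind}. Define
\[
X=\cI\cR(\Phi_q),\qquad\Phi_{q+1}=\Phi_q+X .
\]
By Proposition~\ref{p:inv}, $X$ is admissible, $X(0)=0$ and $\nn X\lap\rho^{q+2}$. This gives the first two bounds in \eqref{ind} at the level $q+1$. From \eqref{defR} and \eqref{BV},
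\begin{align*}
\cR(\Phi_{q+1})={}&\cR(\Phi_q)+(\cL-\cM-\partial_t)X\\
&+2\cB(\Phi_q^\s-\ell_V,X)+\cB(X^\s,X^\s+2X^\f)+2\cB(X^\s,\Phi_q^\f)\\
&+\lambda^{-1}\cH(\Phi_{q+1})\diamond X^\f+\lambda^{-1}\big(\cH(\Phi_{q+1})-\cH(\Phi_q)\big)\diamond\Phi_q^\f .
\end{align*}
The first line has norm $\lap\rho^{q+3}$ by Proposition~\ref{p:inv}. By \eqref{Zbd} and \eqref{ind} we have $[\Phi_q^\s-\ell_V]_1\lap\rho$. So Lemma~\ref{l:bil} and \eqref{gain} show that the second line has norm
\[
\lap\big(\rho+\nn X+K_1^{-1/2}\big)\nn X\lap\rho^{q+3}.
\]
The third line has norm $\lap N^{-1/6}\nn X$, by Lemma~\ref{l:bil} and \eqref{Hbd}. This proves the last bound in \eqref{ind}.

Finally, $\Phi_0$ is affine in $h$ and $\cR$ is cubic. The linear map $\cI$ depends only on $V$ and on the degree bounds, and these do not depend on $h$. Hence $\Phi_q$ is a polynomial in $h$ of degree at most $3^q$. Proposition~\ref{p:it} is proved.\qed

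\appendix

\section{Convergence of the viscosity}\label{a:visc}

We prove the last claim of Proposition~\ref{p:corr}. The reduction to moments follows \cite{CGT24,KRYZ25}. Here \eqref{rate} allows us to remove the low frequencies first.

Fix trigonometric polynomials $\phi,\phi'$, a number $\delta\in(0,1)$ and an integer $n\ge2$. Let $\mathsf P=\Pi_{>\delta N}(J_2+\dots+J_n)$. Let $\Psi'=\mathsf P\Psi'$ solve $\mathsf P(\cL\Psi'+w(\phi))=0$. With $\Psi=\Psi(\phi)$ we have $\mathsf P\cL(\Psi'-\mathsf P\Psi)=\mathsf P\cA(1-\mathsf P)\Psi$. So \eqref{sector} and \eqref{rate} give
\[
\|\Psi-\Psi'\|_1\lesssim\sqrt n\,\big(e^{-c\sqrt n}+\delta^\alpha\big)|\nabla\phi|,
\]
uniformly in $N$. It is therefore enough to show that $\la\Psi',w(\phi')\ra$ converges to $(\nabla\phi,\nabla\phi')$ times a constant independent of $\phi,\phi'$.

Let $\cK=\cD^{-1/2}\mathsf P\cA\mathsf P\cD^{-1/2}$ and $z(\phi)=\cD^{-1/2}\mathsf Pw(\phi)$. Then $\cK$ is skew-symmetric with norm $\lesssim\sqrt n$, and
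\[
\la\Psi',w(\phi')\ra=\la(\nu-\cK)^{-1}z(\phi),z(\phi')\ra .
\]
By Weierstrass' theorem it suffices to treat the moments $\la\cK^jz(\phi),z(\phi')\ra$. After complexification, translation invariance allows us to take $\phi=ae^{ik\cdot x}$ and $\phi'=a'e^{ik\cdot x}$ with $a,a'\perp k$.

Inserting \eqref{Apm} expresses the moment as a sum over finitely many diagrams. In each of them one particle undergoes $j+2$ successive splittings and mergers, and ends as one particle. So $j$ is even, and there are $p=(j+2)/2$ splittings. Each splitting introduces one free wave vector $l_i\in\mathbb Z^3$. All internal wave vectors are integer combinations of $k$ and the $l_i$, with lengths in $(\delta N,N]$. Summing over polarizations produces the projections orthogonal to them.

The two outer vertices are linear in $k\otimes a$ and $k\otimes\bar a'$. The $j$ inner vertices are homogeneous of degree one in the wave vectors. There are $j+1$ factors $\cD^{-1}$ and a factor $\lambda^{j+2}$. Thus each diagram has the form
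\[
N^{-3p}\sum_{l\in\mathbb Z^{3p}}\mathsf H(l/N,k/N)\big[k\otimes a,k\otimes\bar a'\big],
\]
where $\mathsf H$ is bounded, has bounded support in its first argument, and is covariant under $O(3)$.

If some internal wave vector does not depend on $l$, the diagram vanishes for large $N$. Otherwise $\mathsf H$ is continuous at $(y,0)$ for almost every $y\in\mathbb R^{3p}$, and the Riemann sum converges to $\int\mathsf H(y,0)\,\dif y$. This is an isotropic tensor of order four, hence a combination of products of Kronecker symbols. Since $a,a'\perp k$, its value is a constant times $|k|^2a\cdot\bar a'$. This proves the existence of $\nu_*$.

For the bounds on $\nu_*$, let $E$ be the symmetric part of $\nabla\phi$, and let $\pi_l$ be the projection orthogonal to $l$. The average of $|\pi_lE\pi_l|^2$ over the directions of $l$ is $\frac7{15}|E|^2$. Also $\int|E|^2=\frac12|\nabla\phi|^2$ and $\sum_{0<|l|\le N}|l|^{-2}\sim4\pi N$. Hence
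\[
\|w(\phi)\|_{-1}^2\to\frac{4\pi\theta}{(2\pi)^3}\cdot\frac7{30}|\nabla\phi|^2=\frac{7\theta}{60\pi^2}|\nabla\phi|^2 .
\]
The upper bound follows from $\la\Psi,w(\phi)\ra=\nu\|\Psi\|_1^2\le\nu^{-1}\|w(\phi)\|_{-1}^2$. The strict inequality $\nu_*>\nu$ follows from $\|w(\phi)\|_{-1}=\|J_2\cL\Psi\|_{-1}\lesssim\|\Psi\|_1$.\qed

\section{Estimates for linear equations}\label{a:lin}

In the next two lemmas, $\mathcal V$ is a finite dimensional space of polynomials of mean zero that is invariant under $\cD$, and $\cK$ is a skew-symmetric operator on $\mathcal V$. Let $\Lambda\ge1$ and $\beta\ge0$. We consider
\begin{equation}\label{abs}
(\partial_t+\beta+\nu\cD-\cK)X=r,\qquad X(0)=0 .
\end{equation}
The first lemma is the argument of Combes and Thomas \cite{CT73}.

\begin{lemma}\label{l:CT}
Let $E_0,E_1,\dots$ be orthogonal projections that commute with $\cD$ and sum to the identity on $\mathcal V$. Suppose that $\|E_j\cK E_iF\|_{-1}\le\Lambda2^{-|i-j|}\|F\|_1$ for $i\ne j$. Let $\omega=\sum_i2^{\epsilon i}E_i$ with $0\le\epsilon\le c/\Lambda$, where $c=c(\nu)>0$ is small. Then $(\nu\cD-\cK)X=r$ implies $\|\omega X\|_1\lesssim\|\omega r\|_{-1}$, and \eqref{abs} implies $\sup_t\|\omega X\|\lesssim\sup_t\|\omega r\|_{-1}$.
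\end{lemma}

\begin{proof}
By Schur's test, the norm of $\omega\cK\omega^{-1}-\cK$ from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$ is at most $\Lambda\sum_{k\in\mathbb Z}2^{-|k|}|2^{\epsilon k}-1|\le\nu/2$. Test the equation with $\omega^2X$ and use $\la\cK\omega X,\omega X\ra=0$.
\end{proof}

\begin{lemma}\label{l:MR}
Suppose that the polynomials in $\mathcal V$ have degree $\lap1$, and that $\|\cK F\|_{-1}\le\Lambda\|F\|_1$ with $\Lambda\lap1$. Then \eqref{abs} implies
\[
\sup_t\big(\|X\|_1+\beta^{1/2}\|X\|+\beta\|X\|_{-1}+\|\partial_tX\|_{-1}\big)\lap\sup_t\|r\|_{-1}.
\]
\end{lemma}

\begin{proof}
Let $A=\beta+\nu\cD-\cK$ and $\vartheta=c/\Lambda$ with $c$ small. If $\arg z=\pm(\pi/2+\vartheta)$, then for complex $F$
\[
\operatorname{Re}\big(e^{\mp i\vartheta}\la(z+A)F,F\ra\big)\ge\tfrac\nu2\|F\|_1^2 .
\]
So on these two rays $(z+A)^{-1}$ is bounded from $\|\cdot\|_{-1}$ to $\|\cdot\|_1$. The spectrum of $-A$ lies to their left. Cauchy's formula along the rays gives $\|e^{-tA}F\|_1\lesssim\Lambda t^{-1}\|F\|_{-1}$. We also have the trivial bound $\|e^{-tA}F\|_1\lap N^2\|F\|_{-1}$. Integrating the minimum of the two bounds $\|X\|_1$.

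Next, $(\partial_t+\beta)X=r-\nu\cD X+\cK X$, and the right hand side is now bounded in $\|\cdot\|_{-1}$. This bounds $\beta\|X\|_{-1}$ and then $\|\partial_tX\|_{-1}$. Interpolation bounds $\beta^{1/2}\|X\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:det}]
By Proposition~\ref{p:corr} and dominated convergence, $P_{K_1}U$ solves the equation for $V$ up to an error that tends to zero in $C([0,T];H^k)$ for every $k$. Let $k\ge2$ and $y=\|V-P_{K_1}U\|_{H^k}^2$. The operator $A_N$ commutes with $\Delta$ and dominates $-\nu\Delta$, and $H^k$ is an algebra. Hence $y'\lesssim y+y^2+o(1)$ with $y(0)=0$, and so $V\to U$.

The same energy estimates for the linearized equation and for its adjoint give (1), as well as the convergence of $S_N(t,s)^*\phi$. For $\phi\in H_{K_1}$ let $\phi_\tau=S_N(t,\tau)^*\phi$. Then
\begin{align*}
|\phi|^2&=|\phi_s|^2+2\int_s^t\big((A_N+M_\s)\phi_\tau,\phi_\tau\big)\dif\tau,\\
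\big((\Id+\mathsf C_N)\phi,\phi\big)&=|\phi_s|^2+2\int_s^t(A_N\phi_\tau,\phi_\tau)\,\dif\tau .
\end{align*}
The operator $M_\s+M_\s^*$ is bounded on $L^2$, so $\Id+\mathsf C_N\lesssim\Id$. By Poincar\'e's inequality $|(M_\s\phi_\tau,\phi_\tau)|\lesssim(A_N\phi_\tau,\phi_\tau)$, which gives the lower bound. For \eqref{lin}, the analogue of the last expression is the variance of $(\xi(t),\phi)$. Hence $\mathsf C$ is given by the analogue of \eqref{cov}, and the matrix elements of $\mathsf C_N$ converge uniformly to those of $\mathsf C$.

Finally, let $\mathsf J=(-\Delta)^{7/16}$. Since $M_\s$ is bounded from $L^2$ to $H^{-1}$, Duhamel's formula gives $|\mathsf JS_N(t,\tau)\phi|\lesssim(t-\tau)^{-7/16}|\phi|$. By \eqref{cov}, $\mathsf J\mathsf C_N\mathsf J$ is uniformly bounded on $L^2$, and so is $\mathsf J\mathsf C\mathsf J$. Since $\sum_{k\ne0}|k|^{-7/2}<\infty$, the operator $\mathsf J^{-1}$ belongs to the Schatten class of order four. Thus $\mathsf C_N-P_K\mathsf C_NP_K$ tends to zero in Hilbert--Schmidt norm as $K\to\infty$, uniformly in $N,s,t$, and likewise for $\mathsf C$. This proves (2).
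\end{proof}

\begin{thebibliography}{AHKM21}

\bibitem[AHKM21]{AHKM21} S. Armstrong, A. Hannukainen, T. Kuusi, J.-C. Mourrat. An iterative method for elliptic problems with rapidly oscillating coefficients. ESAIM Math. Model. Numer. Anal. 55 (2021), 37--55.

\bibitem[BEM03]{BEM03} O. Benois, R. Esposito, R. Marra. Equilibrium fluctuations for lattice gases. Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003), 743--777.

\bibitem[BGME22]{BGME22} D. Bandak, N. Goldenfeld, A. A. Mailybaev, G. Eyink. Dissipation-range fluid turbulence and thermal noise. Phys. Rev. E 105 (2022), 065113.

\bibitem[BGSS23]{BGSS23} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella. Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations. Ann. of Math. 198 (2023), 1047--1201.

\bibitem[CGT24]{CGT24} G. Cannizzaro, M. Gubinelli, F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. Comm. Math. Phys. 405 (2024); arXiv:2304.05730.

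\bibitem[CK24]{CK24} G. Cannizzaro, J. Kiedrowski. Stationary stochastic Navier--Stokes on the plane at and above criticality. Stoch. Partial Differ. Equ. Anal. Comput. 12 (2024), 247--280.

\bibitem[CKM26]{CKM26} G. Cannizzaro, T. Klose, Q. Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945.

\bibitem[CMT25]{CMT25} G. Cannizzaro, Q. Moulard, F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.

\bibitem[COS23]{COS23} C. Caraci, J. Oldenburg, B. Schlein. Quantum fluctuations of many-body dynamics around the Gross--Pitaevskii equation. arXiv preprint, 2023.

\bibitem[CT73]{CT73} J. M. Combes, L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. Comm. Math. Phys. 34 (1973), 251--270.

\bibitem[CY92]{CY92} C.-C. Chang, H.-T. Yau. Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium. Comm. Math. Phys. 145 (1992), 209--234.

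\bibitem[DH26]{DH26} A. Debussche, M. Hofmanov\'a. Fluctuation dynamics in randomly advected Navier--Stokes equations below critical scaling. arXiv:2607.16132.

\bibitem[EMY96]{EMY96} R. Esposito, R. Marra, H.-T. Yau. Navier--Stokes equations for stochastic particle systems on the lattice. Comm. Math. Phys. 182 (1996), 395--456.

\bibitem[FNS77]{FNS77} D. Forster, D. R. Nelson, M. J. Stephen. Large-distance and long-time properties of a randomly stirred fluid. Phys. Rev. A 16 (1977), 732--749.

\bibitem[GHW23]{GHW23} B. Gess, D. Heydecker, Z. Wu. Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality. arXiv:2311.02223.

\bibitem[GIP15]{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski. Paracontrolled distributions and singular PDEs. Forum Math. Pi 3 (2015), e6.

\bibitem[Hai14]{Hai14} M. Hairer. A theory of regularity structures. Invent. Math. 198 (2014), 269--504.

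\bibitem[Hop52]{Hop52} E. Hopf. Statistical hydromechanics and functional calculus. J. Rational Mech. Anal. 1 (1952), 87--123.

\bibitem[HZZ23]{HZZ23} M. Hofmanov\'a, R. Zhu, X. Zhu. Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise. Arch. Ration. Mech. Anal. 247 (2023); arXiv:2112.14093.

\bibitem[Jan97]{Jan97} S. Janson. Gaussian Hilbert Spaces. Cambridge University Press, 1997.

\bibitem[JM18]{JM18} M. Jara, O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem[JP24]{JP24} R. Jin, N. Perkowski. Fractional stochastic Landau--Lifshitz Navier--Stokes equations in dimension $d\ge3$: existence and (non-)triviality. arXiv:2403.04911.

\bibitem[KRYZ25]{KRYZ25} S. Kotitsas, M. Romito, Z. Yang, X. Zhu. Gaussian fluctuations for the stochastic Landau--Lifshitz Navier--Stokes equation in dimension $d\ge2$. arXiv:2512.04567.

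\bibitem[LL87]{LL87} L. D. Landau, E. M. Lifshitz. Fluid Mechanics. Pergamon Press, 1959; second edition, 1987.

\bibitem[LY97]{LY97} C. Landim, H.-T. Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. Probab. Theory Related Fields 108 (1997), 321--356.

\bibitem[OS06]{OS06} J. M. Ortiz de Z\'arate, J. V. Sengers. Hydrodynamic Fluctuations in Fluids and Fluid Mixtures. Elsevier, 2006.

\bibitem[QY98]{QY98} J. Quastel, H.-T. Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. Ann. of Math. 148 (1998), 51--108.

\bibitem[ZZ15]{ZZ15} R. Zhu, X. Zhu. Three-dimensional Navier--Stokes equations driven by space-time white noise. J. Differential Equations 259 (2015), 4443--4508.

\end{thebibliography}
\end{document}
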